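# One sensor suffices: accurate filtering of the two-dimensional Navier–Stokes equations at every Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known accuracy theorems for filtering the 2D Navier–Stokes equations use a number of linear measurements that grows with the Reynolds number. We remove this growth for three classes of forces.

- After a generic, arbitrarily small, time-periodic perturbation of the force in four Fourier modes, *every* nonzero scalar linear measurement supports a constant-gain filter that is globally exponentially stable and has mean-square error $O(\sigma^2)$. Here $\sigma$ is the noise level.
- With unknown white-noise forcing in four modes, five measurements suffice. To leading order the optimal filter is then as accurate as if all modes were observed.
- For a generic steady force, almost every single linear functional is determining and permits accurate filtering.

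## 1. Introduction

On $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$, with normalised measure, let $H^s$ be the Sobolev space of real mean-zero functions, with norm $|u|_s=\|(-\Delta)^{s/2}u\|_{L^2}$. Write $H=H^0$, $|\cdot|=|\cdot|_0$, $H^\infty=\bigcap_sH^s$ and $e_k=e^{\mathrm ik\cdot x}$. The vorticity equation is

$$\partial_t\omega=\nu\Delta\omega-\tfrac12B(\omega,\omega)+\text{force},\qquad B(u,v)=\mathcal Ku\cdot\nabla v+\mathcal Kv\cdot\nabla u,\tag{1}$$

where $\mathcal K=\nabla^\perp\Delta^{-1}$.

A *sensor* is a linear functional $\ell\in\bigcup_sH^{-s}$. Examples are one Fourier coefficient, or one velocity component at one point. A sensor produces the data
$$dY=\ell(\omega)\,dt+\sigma\,dV,$$
where $V$ is a standard Brownian motion. It is *determining* if, for any two solutions, $\ell(\omega(t)-\tilde\omega(t))\to0$ implies $|\omega(t)-\tilde\omega(t)|\to0$. We ask how many sensors are needed to track $\omega$.

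### Previous results

Blömker, Law, Stuart and Zygalakis [4] proved accuracy and stability of the 3DVAR filter when sufficiently many low modes are observed. There are corresponding results for nudging [1, 2], for the optimal filter [15], and for ensemble Kalman filters [3, 16]. All rest on the Foias–Prodi mechanism [5], in which viscosity damps every unobserved scale. The required number of sensors therefore diverges as $\nu\to0$.

The classical bounds for determining modes and nodes are of the order of the Grashof number [11]. For generic nodes they are of the order of the attractor dimension [8].

Kalantarov, Kostianko and Zelik [12] showed that, for generic steady forces, one generic *nonlinear* (polynomial) functional is determining. They also showed that the linear analogue fails for general equations, and asked what happens for prescribed classes of functionals (see also [10]).

For the degenerately forced stochastic equation of Hairer and Mattingly [9], Tong and van Handel [20] proved that the optimal filter forgets its prior. Their result does not say that it tracks the signal.

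I know of no earlier result in which a number of fixed linear sensors independent of $\nu$ is shown to suffice.

### New results

Let $\alpha=(1,0)$ and $\beta=(1,1)$. Let $E\subset H$ be the four-dimensional space spanned by the sines and cosines of $\alpha\cdot x$ and $\beta\cdot x$, and let $\varphi_1,\dots,\varphi_4$ be these functions, normalised. Let $P$ be the orthogonal projection onto $E$, and $Q=\mathrm{Id}-P$.

Put $I=[\frac12,1]$. A *gain* is a step function $\kappa$ on $I$ whose values are trigonometric polynomials in $H$. For a 1-periodic force, let $\Phi_t$ be the solution operator of (1) from time $0$. Let $\pi_R$ be the nearest-point projection onto the ball $\mathcal B_R=\{|u|\le R\}$. Consider the filter $m(n+t)=\Phi_tm_n$, $0\le t<1$, where

$$m_{n+1}=\pi_R\Big(\Phi_1m_n+\int_I\kappa(t)\big[dY(n+t)-\ell(\Phi_tm_n)\,dt\big]\Big).\tag{2}$$

As in 3DVAR, the forecast is corrected by a fixed linear function of the innovation. The truncation follows [15]. If $\nu R$ exceeds the supremum of the $H$-norm of the force, then $\mathcal B_R$ is forward invariant and absorbs every solution.

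**Theorem A (periodic forces).** *Let $f\in C^\infty(\mathbb R/\mathbb Z;H^\infty)$ be arbitrary, for instance steady. There is a residual set $\mathcal G\subset C^\infty(\mathbb R/\mathbb Z;E)$ such that the following holds for the force $f+g$, $g\in\mathcal G$.*

*For every $\nu>0$, every sensor $\ell\ne0$, every $R>\nu^{-1}\sup_t|f+g|$ and every $\gamma>0$, there are a gain $\kappa$ and a constant $C$ with these properties, for initial states in $\mathcal B_R$.*

1. *(Stability.) Two runs of (2) with the same data satisfy $|m(t)-m'(t)|\le Ce^{-\gamma t}|m_0-m_0'|$, whatever the data.*
2. *(Accuracy.) $\mathbb E|m(t)-\omega(t)|^2\le C\big(e^{-2\gamma t}|m_0-\omega(0)|^2+\sigma^2\big)$ for all $t,\sigma\ge0$.*

*Moreover, every nonzero sensor is determining, at every viscosity.*

Next let $f\in H^\infty$ and $q_1,\dots,q_4>0$, and consider

$$d\omega=\big(\nu\Delta\omega-\tfrac12B(\omega,\omega)+f\big)dt+\sum_{j=1}^4q_j\varphi_j\,dW_j .\tag{3}$$

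We start the signal at time $-1$, so that it is smooth for $t\ge0$. We assume $\mathbb E\exp(c|\omega(-1)|^2)<\infty$ for some $c>0$. For $t\ge0$ we observe

$$dY_0=\ell(\omega)\,dt+\sigma\,dV_0,\qquad dY_j=\langle\omega,\varphi_j\rangle\,dt+\sigma\,dV_j\quad(1\le j\le4).$$

The Brownian motions $W_j,V_j$ and the initial state are independent. The optimal filter is $\bar\omega(t)=\mathbb E[\omega(t)\mid Y|_{[0,t]}]$. It has no access to $W$.

**Theorem B (white-noise forces).** *Let $\nu,\gamma>0$, and let $\ell$ be any sensor with $\ell Q\ne0$.*

1. *There is $C$ such that $\mathbb E|Q(\omega(t)-\bar\omega(t))|^2\le C(\sigma^2+e^{-2\gamma t})$ for all $t\ge0$ and $0<\sigma\le1$.*
2. *If $\ell$ vanishes on $E$, for instance if it is any other Fourier coefficient, then*
$$\lim_{\sigma\to0}\ \limsup_{t\to\infty}\Big|\sigma^{-1}\mathbb E|\omega(t)-\bar\omega(t)|^2-(q_1+q_2+q_3+q_4)\Big|=0 .$$
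*The same formula holds if all remaining Fourier coefficients are also observed, each with independent noise of strength $\sigma$.*
3. *If $W$ is known, one sensor suffices: for any $\ell\neq0$, the conditional mean given $Y_0$ and $W$ has mean-square error at most $C(\sigma^2+e^{-2\gamma t})$.*

The last theorem concerns exactly the dynamics of [4]. Let $\mathcal A_f$ be the global attractor for the steady force $f$.

**Theorem C (steady forces).** *Fix $\nu>0$ and a nondegenerate centred Gaussian measure on $H$. For every $f$ in a residual subset of $H^\infty$ and almost every $\psi\in H$, the sensor $\ell=\langle\cdot,\psi\rangle$ has the following properties.*

1. *The map $a\mapsto(\ell(\Phi_ta))_{0\le t\le1}$ is injective on $\mathcal A_f$, and $\ell$ is determining.*
2. *There is an estimator $m(t)$, using only the data on $[t-1,t]$, such that $\limsup_{t\to\infty}\mathbb E|m(t)-\omega(t)|^2\to0$ as $\sigma\to0$, uniformly over solutions $\omega$.*

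**Scope.** Theorem A is false for $g=0$. Indeed, some smooth forces have two steady states [21]. The rescaling $\omega\mapsto N^2\omega(Nx)$, $f\mapsto N^4f(Nx)$ makes both invisible to any prescribed finite set of modes.

It is the number of sensors that is independent of $\nu$. The constants are not, and those given by the proofs are very large. Theorem C gives no rate.

**Ideas and credit.** In Theorems A and B, the time variation of the force modulates unobserved modes into the observed signal, and the gain demodulates them. This is an observability counterpart of the quadratic-variation and bracket arguments of [13, 9]. Generic inputs were used for finite-dimensional observability by Sussmann [18]. In Theorem C, small-scale components of the force create sidebands, through which linear sensors see nonlinear functions of the flow.

## 2. Standard estimates

Let $\Pi\in\{\mathrm{Id},Q\}$. We use the linear equation in $\Pi H$

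$$\partial_t\rho=\nu\Delta\rho-\Pi B(v,\rho)+F,\qquad 0\le t\le1.\tag{4}$$

The difference of two solutions $\omega,\tilde\omega$ of (1) solves (4) with $\Pi=\mathrm{Id}$, $v=\frac12(\omega+\tilde\omega)$ and $F=0$.

**Lemma 1.** *Let $s\ge0$ and $0\le t_0<t_1\le1$. The following hold, with constants locally uniform in $\nu$.*

*(a)* $\ \sup|\rho|+\|\rho\|_{L^2H^1}\le C\exp\big(C\int_0^1|v|_1^{4/3}\big)\big(|\rho(0)|+\int_0^1|F|\big)$.

*(b)* $\ \sup_{[t_1,1]}|\rho|_s\le C\big(1+\sup_{[t_0,1]}|v|_s\big)^C\sup_{[t_0,1]}(|\rho|+|F|_s)$. *If $\rho(t_0)=0$, one may take $t_1=t_0$.*

*(c) Suppose $z=Q\omega$ satisfies $\partial_tz=\nu\Delta z-\frac12QB(\omega,\omega)+Qf$ with $f$ smooth. Then*
$$\sup_{[t_1,1]}(|\omega|_s+|\partial_tz|_s)\le C\big(1+\sup_{[0,1]}|\omega|\big)^C.$$

*Proof.* Since $\|\mathcal K\rho\|_{L^\infty}\le C|\rho|^{1/2}|\rho|_1^{1/2}$,
$$|\langle B(v,\rho),\rho\rangle|=|\langle\mathcal K\rho\cdot\nabla v,\rho\rangle|\le\tfrac\nu2|\rho|_1^2+C|v|_1^{4/3}|\rho|^2 .$$
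Gronwall's inequality gives (a).

Writing $B$ in divergence form gives $|B(u,v)|_{s-3/2}\le C|u|_s|v|_s$ for $s\ge0$. The heat semigroup maps $H^{s-3/2}$ to $H^{s+1/4}$ with norm $O(t^{-7/8})$. So each use of Duhamel's formula gains a quarter of a derivative on a slightly shorter interval, at polynomial cost. No shortening is needed for zero initial data. Iteration gives (b). It also gives (c), because all norms on $E$ are equivalent. ∎

## 3. Reconstruction from one scalar signal

Let $T_j=\Pi B(\varphi_j,\cdot)$, acting on $\Pi H^\infty$. For a word $w=(j_1,\dots,j_n)$, possibly empty, put $T_w=T_{j_1}\cdots T_{j_n}$.

**Lemma 2.** *Let $\ell\Pi\ne0$ and $\varepsilon>0$. There are finitely many words $w$ and real trigonometric polynomials $\chi_w$ such that*
$$\Big|\rho-\sum_w\ell(T_w\rho)\chi_w\Big|\le\varepsilon|\rho|_1\qquad\text{for all }\rho\in\Pi H^\infty.$$

*Proof.* Complexify. Let $\Gamma$ be the set of wave vectors of $\Pi H$, that is, $\mathbb Z^2\setminus\{0\}$ or $\mathbb Z^2\setminus\{0,\pm\alpha,\pm\beta\}$. The algebra $\mathfrak A$ spanned by the $T_w$ is generated by the weighted shifts
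$$S_je_k=\Pi B(e_j,e_k)=(j^\perp\cdot k)\big(|j|^{-2}-|k|^{-2}\big)\Pi e_{k+j},\qquad j\in\{\pm\alpha,\pm\beta\}.$$
Draw an arrow $k\to k+j$ when $S_je_k\neq0$.

*Step 1: the directed graph on $\Gamma$ is strongly connected.* Write $[m,n]=m\alpha+n\beta$. Provided the target lies in $\Gamma$:

- a step $\pm\alpha$ is allowed unless $n=0$ or $[m,n]=\pm[1,-1]$;
- a step $\pm\beta$ is allowed unless $m=0$ or $[m,n]=\pm[2,-1]$.

Each open quadrant, with these four exceptional points removed, is therefore strongly connected. Adjacent quadrants communicate in both directions through $[\pm3,0]$ and $[0,\pm3]$. The remaining vertices of $\Gamma$ are attached by the two-way arrows
$$[1,-1]\leftrightarrow[1,-2],\quad[2,-1]\leftrightarrow[3,-1],\quad[m,0]\leftrightarrow[m,1],\quad[0,n]\leftrightarrow[1,n]\qquad(m,n>0)$$
and their negatives.

*Step 2: a finite-rank projection.* Let $\mathfrak J$ be the space of operators that, for every $s$, are limits of elements of $\mathfrak A$ in the operator norm $H^{-s}\to H^s$. Each $S_j$ has order one, so $\mathfrak J$ is stable under left and right multiplication by $\mathfrak A$.

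The commutator $D=S_\alpha S_{-\alpha}-S_{-\alpha}S_\alpha$ is diagonal with real eigenvalues $d(k)$. For $k=(k_1,k_2)$ with $|k|\ge3$,
$$d(k)=k_2^2(1-|k|^{-2})\big(|k-\alpha|^{-2}-|k+\alpha|^{-2}\big)=\frac{4k_1k_2^2(1-|k|^{-2})}{|k-\alpha|^2|k+\alpha|^2}.$$
Thus $d\not\equiv0$ and $d(k)=O(|k|^{-1})$. So $|d|$ attains its maximum $d_*$ on a finite set $\Gamma_*$, and $|d|\le\theta d_*$ elsewhere, for some $\theta<1$. Off $\Gamma_*$ we have $|k|^{2s}|d(k)/d_*|^{2n}\le C_s\theta^{2n-2s}$ for $n\ge s$. Hence the projection $P_*=\lim_n(D/d_*)^{2n}$ onto the modes in $\Gamma_*$ belongs to $\mathfrak J$.

*Step 3: rank one.* Fix $k_*\in\Gamma_*$. Let $S$ be a product of shifts with $Se_{k_*}\ne0$, and suppose that $Se_{k'}\ne0$ for another $k'\in\Gamma_*$.

Since $\mathbb Z^2\setminus\Gamma$ is finite and nonempty, there is $l\notin\Gamma$ with $l+k_*-k'\in\Gamma$. By Step 1 we can prolong $S$ so that it sends $e_{k_*}$ to a nonzero multiple of $e_{l+k_*-k'}$. The longer product shifts wave vectors by $l-k'$, so it kills $e_{k'}$.

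After finitely many repetitions, $SP_*$ kills every mode except $e_{k_*}$. Multiplying on both sides by shifts and using Step 1, we find that $\rho\mapsto\hat\rho(k)e_l$ belongs to $\mathfrak J$ for all $k,l\in\Gamma$.

Now choose $l\in\Gamma$ with $\ell(e_l)\ne0$. Then each functional $\rho\mapsto\hat\rho(k)$ is a limit, in the dual norm of $H$, of linear combinations of the $\ell T_w$. Approximate the coefficients with $|k|\le2/\varepsilon$ closely enough, discard the others, and take real parts. ∎

We next recover the functions $\ell(T_w\rho(t))$ from the single function $\ell(\rho(t))$.

Fix an integer $r\ge0$, numbers $q_j>0$, and a standard Brownian motion $W$ in $\mathbb R^4$. Call a path $\rho\in C^{r+1}(I;\Pi H^\infty)$ *admissible* if
$$\rho^\sharp:=\partial_t^{r+1}\rho+\sum_jq_jW_jT_j\rho\in C^1(I;H^\infty).$$
No adaptedness is required. Put $[\rho]_s=\|\rho\|_{C^1(I;H^s)}+\|\rho^\sharp\|_{C^1(I;H^s)}$.

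For a gain let $\|\kappa\|=\sup|\kappa|+\operatorname{Var}\kappa$, so that $|\int_I\kappa\,dy|\le\|\kappa\|\sup_I|y-y(\frac12)|$.

**Proposition 3.** *There is a random variable $\Theta\ge1+\sup_{[0,1]}|W|$, depending only on $r$ and $W|_{[0,1]}$, with all moments finite and with the following property.*

*Given $\ell$ with $\ell\Pi\ne0$ and $\varepsilon>0$, there is an integer $s$ such that for every $\delta>0$ there is a deterministic $C$ for which, whenever $\Theta<\infty$, some gain with $\|\kappa\|\le C\Theta^s$ satisfies*
$$\Big|\rho(1)-\int_I\kappa(t)\,\ell(\rho(t))\,dt\Big|\le\varepsilon|\rho(1)|_1+\delta\,\Theta^s[\rho]_s\tag{5}$$
*for all admissible $\rho$.*

*Proof. The demodulators.* Divide $I$ into $M$ equal cells. Divide each cell into $M$ blocks of length $(r+2)h$, so that $h=1/(2(r+2)M^2)$. For a block with left endpoint $t$, define
$$\nabla_hy(t)=\int_{[0,1]^{r+1}}\Big[y\big(t+h+h\textstyle\sum u_i\big)-y\big(t+h\sum u_i\big)\Big]du .$$
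If $\Delta_h$ is the forward difference, then $h^{-r-1}\Delta_h^{r+2}y(t)=\nabla_h(y^{(r+1)})(t)$ for $y\in C^{r+1}$.

The variables $\xi_j(t)=\nabla_hW_j(t)$, over all $j$ and all blocks, are independent centred Gaussians of variance $ch$, where $c=c(r)>0$. For a bounded function $y$, let $\mathcal D_j^My$ be the step function whose value on the cell $J$ is
$$-\frac1{q_j\,c\,hM}\sum_{t\in J}\xi_j(t)\,h^{-r-1}\Delta_h^{r+2}y(t).$$
The sum is over the blocks of $J$. Set
$$\eta_M=\max_{J,i,j}\Big|\frac1{chM}\sum_{t\in J}\xi_i(t)\xi_j(t)-\delta_{ij}\Big|+\frac{\max|\xi|^2}{hM}+(1+\sup|W|)\max|\xi| .$$

For $p\ge4$, the three terms have $L^p$ norms $O(M^{-1/2+1/p})$, $O(M^{-1+2/p})$ and $O(M^{-1+1/p})$. Here we use the moment bound for sums of independent centred variables, and bound each maximum by an $\ell^p$ sum. So $\|\eta_M\|_{L^p}\le C_pM^{-1/4}$. Summing over $M$ with $p>8$ shows that
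$$\Theta=1+\sup_{[0,1]}|W|+\sup_MM^{1/8}\eta_M$$
has all moments. In the supremum norm, $\|\mathcal D_j^M\|\le CM^{2r+4}\Theta$.

*One demodulation.* Let $\phi\in H^{-s'}$ with $s'+1\le s$, and let $\rho$ be admissible. Put $y=\phi(\rho)$ and $y_i=\phi(T_i\rho)$. Then
$$y^{(r+1)}=\phi(\rho^\sharp)-\sum_iq_iW_iy_i,$$
and $\phi(\rho^\sharp)$ and the $y_i$ have $C^1$ norms at most $C[\rho]_s$. Therefore
$$h^{-r-1}\Delta_h^{r+2}y(t)=-\sum_iq_i\xi_i(t)y_i(t)+O\big(h(1+\sup|W|)[\rho]_s\big).$$
On each cell, $y_i$ varies by $O([\rho]_s/M)$. Substituting in the definition of $\mathcal D^M_j$ gives
$$\sup_I\big|\mathcal D_j^M\phi(\rho)-\phi(T_j\rho)\big|\le C\eta_M[\rho]_s\le C\Theta M^{-1/8}[\rho]_s.\tag{6}$$

*Iteration.* Let $\ell\in H^{-s_0}$, let $w$ have length $n$, and let $s\ge s_0+n$. We claim that for each $\delta>0$ there are deterministic $M_0,\dots,M_n$ such that
$$\sup_I|\mathcal R_w\,\ell(\rho)-\ell(T_w\rho)|\le\delta\Theta^n[\rho]_s,\qquad \mathcal R_w=\mathcal D_{j_n}^{M_n}\cdots\mathcal D_{j_1}^{M_1}\mathcal R_\emptyset,$$
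where $\mathcal R_\emptyset$ averages over each of $M_0$ equal cells.

For $n=0$ this holds because $\ell(\rho)$ is Lipschitz. If it holds for $w$ with tolerance $\delta'$, then by (6) the error for the word $(w,j)$ is at most
$$C\big(M^{-1/8}+M^{2r+4}\delta'\big)\Theta^{n+1}[\rho]_s .$$
Choose first $M$ and then $\delta'$. This proves the claim.

Finally, $(\mathcal R_wy)(1)=\int_I\kappa_wy\,dt$ for a scalar step function $\kappa_w$ with $\|\kappa_w\|\le C\Theta^n$. Take the words of Lemma 2, choose $s$ large enough for all of them, and put $\kappa=\sum_w\kappa_w\chi_w$, with sufficiently small tolerances. ∎

## 4. Proof of Theorem A

Take $\Pi=\mathrm{Id}$. For continuous periodic $g$ with values in $E$, define
$$L_{\kappa,R}(g,\nu,\ell)=\sup\Big|\rho(1)-\int_I\kappa\,\ell(\rho)\,dt\Big|.$$
The supremum is over solutions of (4) with $F=0$, $|\rho(0)|\le1$ and $v=\frac12(\Phi_tm+\Phi_tm')$, where $m,m'\in\mathcal B_R$.

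**Step 1: $L_{\kappa,R}$ is upper semicontinuous on $C^0\times(0,\infty)\times H^{-s}$.** Take a convergent sequence of parameters, and nearly extremal data $m_n,m_n',\rho_n(0)$. We may assume the data converge weakly in $H$.

By the energy bounds and the Aubin–Lions lemma, a subsequence of the solutions converges in $L^2(0,1;H)$. The limits are the unique weak solutions for the limiting data and parameters. By Lemma 1 and the equation, $\rho_n$ is bounded in $C^1(I;H^{s'})$ for every $s'$. So it converges in $C(I;H^s)$, which proves the assertion.

**Step 2: rough perturbations work.** Fix a smooth $g_0$, an integer $r\ge1$, and a Brownian path on $[0,2]$ with $\Theta<\infty$. Let $U_j$ be the $(r-1)$-fold primitive of $W_j$. Let $b\in C_c^\infty(\frac14,\frac54)$ equal $1$ on $I$. For $q>0$, let $g_q$ be $g_0$ plus the periodisation of $q\,b\sum_jU_j\varphi_j$. Then $g_q\to g_0$ in $C^{r-1}$ as $q\to0$. We claim that
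$$\inf_\kappa L_{\kappa,R}(g_q,\nu,\ell)=0\qquad\text{for all }q,\nu,R>0\text{ and all }\ell\ne0.\tag{7}$$

All bounds below are uniform over $m,m',\rho(0)$ and hold for every $s$. By Lemma 1 and differentiation of the equations, $v$ is bounded in $C^r(I;H^s)$ and $\rho$ is bounded in $C^{r+1}(I;H^s)$.

Differentiating (1) $r-1$ times shows that $\partial_t^rv-q\sum_jW_j\varphi_j$ is bounded in $C^1(I;H^s)$. Now differentiate (4) $r$ times. Every term on the right, except $-B(\partial_t^rv,\rho)$, is bounded in $C^1(I;H^s)$. Hence $\rho$ is admissible with $q_j=q$, and $[\rho]_s\le C_s$.

In (5), choose $\varepsilon$ small, which fixes $s$, and then choose $\delta$ small. This proves (7).

**Step 3: genericity.** For integers $s,n\ge1$, the set
$$\mathcal C_{s,n}=\{(\nu,\ell):\ n^{-1}\le\nu\le n,\ |\ell|_{-s}\le n,\ |\ell|_{-s-1}\ge n^{-1}\}$$
is compact in $\mathbb R\times H^{-s-1}$. Let $\mathcal O_{s,n}$ be the set of continuous $g$ such that $\inf_\kappa L_{\kappa,n}(g,\nu,\ell)<1/n$ for all $(\nu,\ell)\in\mathcal C_{s,n}$.

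By Step 1 and compactness, $\mathcal O_{s,n}$ is open in $C^0$. By (7) it contains every $g_q$, and hence all sufficiently fine mollifications of $g_q$. Since $g_0$ and $r$ were arbitrary, $\mathcal O_{s,n}\cap C^\infty$ is open and dense in $C^\infty$. Let $\mathcal G$ be the intersection of these sets.

**Step 4: conclusion.** Let $g\in\mathcal G$, and let $\nu,\ell,R,\gamma$ be given. For some $s$ and all large $n$ we have $(\nu,\ell)\in\mathcal C_{s,n}$. So there is a gain with $L_{\kappa,R}\le e^{-\gamma}$. The map
$$\Psi(m)=\Phi_1m-\int_I\kappa(t)\,\ell(\Phi_tm)\,dt$$
is then $e^{-\gamma}$-Lipschitz on $\mathcal B_R$. We have
$$m_{n+1}=\pi_R\Big(\Psi(m_n)+\int_I\kappa\,dY(n+\cdot)\Big),$$
$$\omega(n+1)=\pi_R\Big(\Psi(\omega(n))+\int_I\kappa\,d(Y-\sigma V)(n+\cdot)\Big).$$

Since $\pi_R$ is 1-Lipschitz, $|m_{n+1}-m'_{n+1}|\le e^{-\gamma}|m_n-m'_n|$, and
$$|m_{n+1}-\omega(n+1)|\le e^{-\gamma}|m_n-\omega(n)|+\sigma\Big|\int_I\kappa\,dV(n+\cdot)\Big|.$$
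Iterate, and use Lemma 1(a) between integer times. This gives stability and accuracy.

Any two solutions eventually lie in $\mathcal B_R$. Their difference then satisfies $|\rho(n+1)|\le e^{-\gamma}|\rho(n)|+C\sup_{n+I}|\ell(\rho)|$. So $\ell$ is determining. ∎

## 5. Proof of Theorem B

Write $X=P\omega=\sum_jX_j\varphi_j$ and $z=Q\omega$. A random quantity is called $O(\sigma)$ if each of its $L^p$ norms is at most $C_p\sigma$, uniformly in time.

### Moment bounds

Itô's formula on a unit interval, shifted to $[0,1]$, gives
$$e^{\nu\tau}|\omega(\tau)|^2+\frac\nu2\int_0^\tau|\omega|_1^2\le|\omega(0)|^2+C+\mathcal M_\tau,$$
where $\mathcal M$ is a martingale with $d\langle\mathcal M\rangle\le C|\omega|_1^2\,d\tau$. Let $U=\sup_\tau(\mathcal M_\tau-\frac\nu4\int_0^\tau|\omega|_1^2)$. By the exponential martingale inequality, $\mathbb P(U>u\mid\text{past})\le e^{-cu}$. Moreover
$$|\omega(1)|^2\le e^{-\nu}(|\omega(0)|^2+C+U),\qquad\sup_{[0,1]}|\omega|^2+\int_0^1|\omega|_1^2\le C(|\omega(0)|^2+1+U).$$

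Iterating the first inequality gives $\sup_t\mathbb Ee^{c|\omega(t)|^2}<\infty$ for small $c$. Combining the two, for any $n\ge1$ consecutive unit intervals $J_i$ and a smaller $c>0$,
$$\mathbb E\exp\Big(c\sum_i\Big(\sup_{J_i}|\omega|^2+\int_{J_i}|\omega|_1^2\Big)\Big)\le C^n.\tag{8}$$

By Lemma 1(c), the suprema of $|\omega|_s$ and $|\partial_tz|_s$ over unit intervals in $[0,\infty)$ have uniformly bounded moments of all orders. The same holds for the drift $b_j$ in $dX_j=b_j\,dt+q_j\,dW_j$.

### The forced modes

We use the classical high-gain filter (compare [14])
$$d\hat X_j=\frac{q_j}\sigma\,(dY_j-\hat X_j\,dt),\qquad\hat X_j(0)=0.$$
Its error $\zeta_j=\hat X_j-X_j$ solves
$$d\zeta_j=-\frac{q_j}\sigma\zeta_j\,dt+q_j\,d(V_j-W_j)-b_j\,dt.$$
By variation of constants,
$$\|\zeta_j(t)\|_{L^p}\le C_p\big(\sqrt\sigma+e^{-q_jt/\sigma}\big),\qquad\limsup_{t\to\infty}\|\zeta_j(t)\|_{L^2}\le\sqrt{q_j\sigma}+C\sigma.\tag{9}$$

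We also have the identity
$$X_jX_l\,dt=\big[\hat X_j\,dY_l+\hat X_l\,dY_j-\hat X_j\hat X_l\,dt\big]-\sigma\big(\hat X_j\,dV_l+\hat X_l\,dV_j\big)+\zeta_j\zeta_l\,dt.\tag{10}$$
By (9) and the Burkholder–Davis–Gundy inequality, the primitive of $X_jX_l$ on a unit interval therefore differs from a function of the data by $O(\sigma)$, in the supremum norm. The same is plainly true of the primitives of $X_j$ and $\ell(\omega)$.

### Proof of parts 1 and 3

The case $t<1$ follows from the moment bounds, so fix $t\ge1$. Let $\tilde\omega=\tilde X+\tilde z$ be a conditionally independent copy of the whole signal path, given $Y|_{[0,t]}$. Then $(\tilde\omega,Y|_{[0,t]})$ has the same law as $(\omega,Y|_{[0,t]})$. With $\rho=z-\tilde z$,
$$\mathbb E|\rho(t)|^2=2\,\mathbb E|Q(\omega(t)-\bar\omega(t))|^2 .$$

Let $n=\lfloor t\rfloor$ and $t_i=t-n+i$. We work on $[t_i,t_{i+1}]$, shifted to $[0,1]$, with $W$ restarted at $t_i$. Let $\Theta_i$ be the variable of Proposition 3 for $r=0$. The $\Theta_i$ are independent and identically distributed.

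By equality in law and the remarks after (10), the primitives of
$$X-\tilde X,\qquad X_jX_l-\tilde X_j\tilde X_l,\qquad\ell(\rho)=\ell(\omega-\tilde\omega)-\ell(X-\tilde X)\tag{11}$$
are $O(\sigma)$ in the supremum norm.

Put $v=X+\frac12(z+\tilde z)$ and $\mathcal L=\nu\Delta-QB(v,\cdot)$. Then $\partial_\tau\rho=\mathcal L\rho-\partial_\tau G$, where
$$G(\tau)=\int_0^\tau Q\Big[B(X-\tilde X,\tilde z)+\tfrac12B(X,X)-\tfrac12B(\tilde X,\tilde X)\Big].$$
Integrate the first term by parts and use (11). This gives $\sup|G|_s=O(\sigma)$ for every $s$.

Let $\rho^0$ solve $\partial_\tau\rho^0=\mathcal L\rho^0$ with $\rho^0(0)=\rho(0)$. Then $\rho-\rho^0+G$ solves (4) with zero initial value and $F=-\mathcal LG$. By Lemma 1(a,b) and the moment bounds,
$$\sup_{[0,1]}|\rho-\rho^0|_s=O(\sigma)\quad\text{for every }s.\tag{12}$$

Let
$$A_i=1+\sup(|\omega|^2+|\tilde\omega|^2)+\int(|\omega|_1^2+|\tilde\omega|_1^2),$$
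taken over $[t_i,t_{i+1}]$, and let $\Lambda_i=\exp(C_0A_i^{2/3})$.

The path $v-\sum_jq_jW_j\varphi_j$ is $C^1$. By Lemma 1(c), its $C^1(I;H^s)$ norm is at most $\Theta_i$ times a polynomial in $A_i$. So $\rho^0$ is admissible, with
$$(\rho^0)^\sharp=\nu\Delta\rho^0-QB\Big(v-\sum_jq_jW_j\varphi_j,\ \rho^0\Big).$$
Every polynomial in $A_i$ is bounded by a multiple of $\exp(A_i^{2/3})$. Hence Lemma 1 gives, for a suitable $C_0$ *independent of $s$*,
$$|\rho^0(1)|_1\le C'\Lambda_i|\rho(t_i)|,\qquad[\rho^0]_s\le C_s\Theta_i\Lambda_i|\rho(t_i)|.$$

By (11) and (12), the primitive of $\ell(\rho^0)$ is $O(\sigma)$. Applying (5) to $\rho^0$, with $\Pi=Q$, and using (12) again, we obtain
$$|\rho(t_{i+1})|\le\theta_i\Lambda_i|\rho(t_i)|+O(\sigma),\qquad\theta_i=\varepsilon C'+\delta C_s\Theta_i^{s+1}.\tag{13}$$

For any $c>0$ we have $8C_0A^{2/3}\le cA+C$. So (8) and the Cauchy–Schwarz inequality show that a product of $l$ consecutive $\Lambda_i$ has $L^8$ norm at most $C_*^l$, with $C_*$ independent of $\varepsilon$ and $\delta$.

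Choose $\varepsilon$, and then $\delta$, so that $\|\theta_i\|_{L^8}\le e^{-\gamma}/C_*$. The $\theta_i$ are independent. By Hölder's inequality, a product of $l$ consecutive factors $\theta_i\Lambda_i$ therefore has $L^4$ norm at most $e^{-\gamma l}$. Iterating (13) gives
$$\|\rho(t)\|_{L^2(\mathbb P;H)}\le Ce^{-\gamma n}+C\sigma\sum_{l\ge0}e^{-\gamma l}.$$
This proves part 1.

For part 3, take the copy conditionally on $(W,Y_0)$. Put $\rho=\omega-\tilde\omega$, $v=\frac12(\omega+\tilde\omega)$ and $\Pi=\mathrm{Id}$. Now $G=0$, the path $v-\sum_jq_jW_j\varphi_j$ is again $C^1$, and the primitive of $\ell(\rho)$ is $O(\sigma)$. So (13) and its iteration hold unchanged.

### Proof of part 2

The upper bound follows from part 1 and (9), because the conditional mean minimises the mean-square error. Extra data cannot increase that error. It remains to prove the lower bound when extra coefficients of $z$ are observed. By martingale convergence it suffices to treat finitely many of them, with constants independent of their number.

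Fix $L>0$ and $t\ge1$, and put $\tau=L\sigma\le1$ and $t'=t-\tau$. Give the estimator the entire past up to time $t'$ as well. For $0\le u\le\tau$ consider the processes

- $W_j^*(u)=q_j^{-1}\big(X_j(t'+u)-X_j(t')\big)$ and $V_j^*(u)=V_j(t'+u)-V_j(t')$, for $1\le j\le4$;
- $V_\phi^*(u)=\sigma^{-1}\big(Y_\phi(t'+u)-Y_\phi(t')-u\,\phi(z(t'))\big)$, where $\phi$ is $\ell$ or an extra coefficient, and $Y_\phi$ is its record.

Together they form a Brownian motion plus an adapted drift. The components of the drift are $b_j/q_j$, $0$ and $\sigma^{-1}\phi(z(t'+u)-z(t'))$.

Let the *reference law* be the one under which the past keeps its law and these processes are independent Brownian motions, independent of the past. By Girsanov's theorem, the relative entropy of the true law with respect to the reference law is at most
$$\tfrac12\mathbb E\int_0^\tau|\text{drift}|^2\le C(\tau+\tau^3/\sigma^2)\le C_L\sigma.$$
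By Pinsker's inequality, their total variation distance is at most $C_L\sqrt\sigma$.

The data are functions of the past, the $V_\phi^*$, and the processes $q_j\int_0^uW_j^*+\sigma V_j^*(u)$. Under the reference law, estimating $X(t)$ is thus a Kalman–Bucy problem. Its Riccati equations are $p_j'=q_j^2-p_j^2/\sigma^2$ with $p_j(0)=0$. So the conditional law of $X(t)$ is Gaussian with covariance $\sigma\operatorname{diag}(q_j\tanh(q_jL))$.

Let $\xi_L\sim N(0,\operatorname{diag}(q_j\tanh(q_jL)))$. By Anderson's inequality and the total variation bound, every estimator $\check X$ satisfies
$$\mathbb E\min\big(\sigma^{-1}|X(t)-\check X|^2,N\big)\ge\mathbb E\min(|\xi_L|^2,N)-NC_L\sqrt\sigma,$$
uniformly in $t$. Let $\sigma\to0$, and then $N,L\to\infty$. The right side tends to $\sum_jq_j$. ∎

## 6. Proof of Theorem C

We use these classical facts.

- $\mathcal A_f$ is compact, has finite box dimension, and is the union of the bounded complete trajectories [19]. If $f_n\to f$ in $H$, trajectories on $\mathcal A_{f_n}$ have a subsequence converging in $C_{\rm loc}(\mathbb R;H)$ to a trajectory on $\mathcal A_f$. This follows from uniform $H^1$ bounds and the Arzelà–Ascoli theorem.
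- If $f$ is a trigonometric polynomial, trajectories on $\mathcal A_f$ are real analytic in $x$ [7].
- For $f$ in an open dense subset of $H^\infty$ there are finitely many steady states. This is the Sard–Smale argument of [6], applied to the proper Fredholm maps $-\nu\Delta+\frac12B(\cdot,\cdot):H^{s+2}\to H^s$. For smooth $f$, being a regular value does not depend on $s$.

The main point is the following.

**Proposition 4.** *For $f$ in a residual subset of $H^\infty$ the following holds. If $u,v$ are trajectories on $\mathcal A_f$, $u(0)\ne v(0)$, and $u$ is not steady, then $\{u(t)-v(t):0\le t\le1\}$ spans an infinite-dimensional space.*

We first compute the linear response to a rapidly oscillating force. Fix a smooth $f$ and $R>0$. Let $u$ solve (1) on $[-1,1]$ with $|u(-1)|\le R$. Let $\eta_k$ solve
$$\big(\partial_t-\nu\Delta+B(u,\cdot)\big)\eta_k=e_k,\qquad\eta_k(-1)=0.$$
Put $k_0=(1,\mathrm i)\in\mathbb C^2$, $\partial=k_0\cdot\nabla$ and $A_u=-k_0\cdot\mathcal Ku/(2\nu)$. The complex number $A_u(t,x)$ determines the real vector $\mathcal Ku(t,x)$.

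**Lemma 5.** *There are functions $a_j[u](t,x;k)$, $j\ge0$, homogeneous of degree $-2-j$ in $k$, with these properties.*

*(a) $\mathcal P_j=(\nu|k|^2)^{j+1}a_j$ is a polynomial in $k$. Its coefficients are fixed polynomials in $\mathcal Ku$ and its derivatives. Moreover $\mathcal P_j(k_0)=(2\mathrm i\nu)^j(\partial+A_u)^j1$.*

*(b) Let $k,k'\in\mathbb Z^2\setminus\{0\}$, $J\ge0$, and let $\chi$ be a trigonometric polynomial. As the integer $\lambda\to\infty$,*
$$\langle\eta_{\lambda k'}(t),\chi e_{\lambda k}\rangle=\delta_{kk'}\sum_{j\le J}\lambda^{-2-j}\langle a_j[u](t,\cdot;k),\chi\rangle+O(\lambda^{-J-3}),$$
*uniformly in $t\in[0,1]$ and in $u$.*

*Proof.* The operator $\mathcal K$ has multiplier $\mathfrak m(k)=-\mathrm ik^\perp/|k|^2$; we set $\mathcal K1=0$. By Taylor's formula, for smooth $a$,
$$e_{-k}\big(\partial_t-\nu\Delta+B(u,\cdot)\big)(e_ka)=\nu|k|^2a+\sum_{n=1}^N\mathcal L_na+O(|k|^{1-N})\quad\text{in }L^2,$$
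where
$$\mathcal L_1=\mathrm ik\cdot(\mathcal Ku-2\nu\nabla),\qquad\mathcal L_2=\partial_t-\nu\Delta+\mathcal Ku\cdot\nabla,$$
$$\mathcal L_n=\nabla u\cdot\sum_{|\mu|=n-3}\frac{\partial_k^\mu\mathfrak m(k)}{\mu!}(-\mathrm i\nabla)^\mu\qquad(n\ge3).$$
Each $\mathcal L_n$ is homogeneous of degree $2-n$ in $k$. Define
$$a_0=(\nu|k|^2)^{-1},\qquad a_j=-(\nu|k|^2)^{-1}\sum_{n=1}^j\mathcal L_na_{j-n}.$$

Then $\mathcal P_0=1$ and $\mathcal P_j=-\sum_{n=1}^j(\nu|k|^2)^{n-1}\mathcal L_n\mathcal P_{j-n}$. For $n\ge2$, $|k|^{2(n-2)}\mathcal L_n$ is polynomial in $k$. So the terms with $n\ge2$ are polynomials divisible by $k_1^2+k_2^2$, which vanishes at $k_0$. At $k_0$ we have $-\mathcal L_1=2\mathrm i\nu(\partial+A_u)$. This proves (a).

On $[-\frac12,1]$ all derivatives of $u$ are uniformly bounded. There $e_{\lambda k'}\sum_{j\le J+2}a_j(\cdot\,;\lambda k')$ solves the equation for $\eta_{\lambda k'}$ up to $O(\lambda^{-J-3})$ in $L^2$. Its spatial mean is $O(\lambda^{-\infty})$, with time derivatives, and may be subtracted.

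By Lemma 1(a), it differs from $\eta_{\lambda k'}$ by $O(\lambda^{-J-3})$ plus a solution of the homogeneous equation with bounded data at time $-\frac12$. By Lemma 1(b), that solution is bounded in every $H^s$ on $[0,1]$. Its pairing with $\chi e_{\lambda k}$ is therefore $O(\lambda^{-\infty})$. If $k\ne k'$, so is the pairing of the approximate solution, since the $a_j$ are smooth. This proves (b). ∎

**Lemma 6.** *Let $f$ be a trigonometric polynomial, and let $u,v$ be trajectories on $\mathcal A_f$ with $u(0)\ne v(0)$. Suppose that the functions*
$$t\mapsto\langle a_j[u](t,\cdot;k)-a_j[v](t,\cdot;k),\chi\rangle,\qquad0\le t\le1,\tag{14}$$
*for all $j\ge0$, all $k\in\mathbb Z^2\setminus\{0\}$ and all trigonometric polynomials $\chi$, span a finite-dimensional space $\mathcal V$. Then $u$ is steady.*

*Proof.* Put $p_j[u]=(\partial+A_u)^j1$. By polynomial interpolation, $\mathcal P_j(k_0)$ is a fixed linear combination of values of $\mathcal P_j$ at nonzero lattice points. Also, $\mathcal V$ is closed under pointwise limits. So for all $x,n,j$, the function $t\mapsto\partial^n(p_j[u]-p_j[v])(t,x)$ lies in $\mathcal V$.

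Fix $x$ with $\mathcal Ku(0,x)\ne\mathcal Kv(0,x)$. The formal Taylor map $\mathcal T\phi=\sum_n\partial^n\phi(x)\,y^n/n!$ is a homomorphism of differential rings into $\mathbb C[[y]]$. Define $g_t,h_t\in\mathbb C[[y]]$ by
$$g_t'=\mathcal T(A_u(t))\,g_t,\qquad h_t'=\mathcal T(A_v(t))\,h_t,\qquad g_t(0)=h_t(0)=1 .$$
By induction, $\mathcal Tp_j[u]=g_t^{(j)}/g_t$, and likewise for $v$. Hence, in $\mathbb C[[y,y']]$,
$$F_t:=\frac{g_t(y')}{g_t(y)}-\frac{h_t(y')}{h_t(y)}=\sum_j\frac{(y'-y)^j}{j!}\,\mathcal T\big(p_j[u]-p_j[v]\big)(y).$$

Every coefficient of $F_t$, as a function of $t$, lies in $\mathcal V$. So the series $F_t$ span a finite-dimensional space, which is spanned by finitely many of them. Consequently there are finite-dimensional subspaces $S,S'\subset\mathbb C[[y]]$ such that
$$g_t^{-1}\otimes g_t-h_t^{-1}\otimes h_t\in S'\otimes S\qquad\text{for all }t\in[0,1].$$

For small $t$ we have $g_t'(0)\ne h_t'(0)$. Then $g_t,h_t$ are linearly independent, and so are their inverses. It follows that $g_t\in S$ and $g_t^{-1}\in S'$.

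Now consider
$$\mathcal Z=\{([g],[g^*])\in\mathbb P(S)\times\mathbb P(S'):\ gg^*\text{ is a constant series}\}.$$
This is a projective algebraic set. Since $\mathbb C[[y]]$ is an integral domain, the constant $gg^*$ is nonzero, so $g(0)\ne0$ on $\mathcal Z$. Thus $g'(0)/g(0)$ is a regular function on a projective algebraic set, and takes only finitely many values.

So $A_u(t,x)=g_t'(0)$ takes finitely many values for small $t$. By continuity it is constant there. Therefore $\partial_t\mathcal Ku(0,\cdot)$ vanishes on a nonempty open set. By analyticity it vanishes everywhere, and $u$ is steady. ∎

*Proof of Proposition 4.* Call a pair of trajectories on $\mathcal A_f$ *$N$-degenerate* if
$$|u(0)-v(0)|\ge\tfrac1N,\qquad\sup_{[0,1]}|u(t)-u(0)|\ge\tfrac1N,\qquad\dim\operatorname{span}\{u(t)-v(t):t\in[0,1]\}\le N .$$
These conditions pass to limits. So the set $\mathcal N_N\subset H^\infty$ of forces admitting such a pair is closed. It suffices to show that its interior is empty. Suppose not, and choose a trigonometric polynomial $f$ in the interior.

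Fix $J\ge1$, let $K=\{k\in\mathbb Z^2:0<|k|\le J(J+1)\}$, and put
$$f_\lambda=f+\lambda^{-p}\sum_{k\in K}e_{\lambda k}.$$
If $p\ge J+3$ is large enough, then $f_\lambda\in\mathcal N_N$ for all large integers $\lambda$. Choose $N$-degenerate pairs $(u_\lambda,v_\lambda)$ for $f_\lambda$. Along a subsequence they converge to an $N$-degenerate pair $(u,v)$ for $f$.

Let $u_\lambda^0$ be the solution with force $f$ and $u^0_\lambda(-1)=u_\lambda(-1)$. By Lemma 1, $u_\lambda^0\to u$ in $C^\infty([0,1]\times\mathbb T^2)$.

By Lemma 1(a), $w=u_\lambda-u_\lambda^0$ is $O(\lambda^{-p})$ in $L^2H^1$. So $B(w,w)$ is $O(\lambda^{-2p})$ in $L^1H$. A second use of Lemma 1(a) gives
$$u_\lambda=u_\lambda^0+\lambda^{-p}\sum_{k\in K}\eta_{\lambda k}+O(\lambda^{-2p})\quad\text{in }C([-1,1];H),$$
where $\eta$ is the response along $u^0_\lambda$. Since $u_\lambda^0$ is uniformly smooth on $[0,1]$, Lemma 5(b) yields, for $k\in K$,
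$$\lambda^p\langle u_\lambda(t),\chi e_{\lambda k}\rangle=\sum_{j\le J}\lambda^{-2-j}\langle a_j[u^0_\lambda](t,\cdot;k),\chi\rangle+O(\lambda^{-J-3}).$$

For $0<|k|\le J$, apply this to $k,2k,\dots,(J+1)k$. Use homogeneity and invert the Vandermonde matrix $(m^{-2-j})_{1\le m\le J+1,\,0\le j\le J}$. For each $j\le J$ we obtain a linear functional $\ell_\lambda$, independent of the trajectory, with
$$\ell_\lambda(u_\lambda(t))=\langle a_j[u_\lambda^0](t,\cdot;k),\chi\rangle+O(\lambda^{-1}).$$
The same holds for $v_\lambda$.

So each function (14) with $j,|k|\le J$ is a uniform limit of functions $\ell_\lambda(u_\lambda-v_\lambda)$. For fixed $\lambda$, any $N+1$ functions of the latter kind are linearly dependent. Hence the functions (14) with $j,|k|\le J$ span a space of dimension at most $N$.

The pair $(u,v)$ depends on $J$. Let $J\to\infty$ and extract a limit, which by Lemma 1 is a limit in $C^\infty([0,1]\times\mathbb T^2)$. We get an $N$-degenerate pair for $f$ for which all the functions (14) span a space of dimension at most $N$. This contradicts Lemma 6. ∎

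*Proof of Theorem C.* Let $f$ satisfy Proposition 4 and have finitely many steady states. Almost every $\ell$ separates the steady states. For the other pairs we use the covering argument familiar from embedding theory [17].

Let $d$ exceed the box dimension of $\mathcal A_f$, and fix an integer $n>2d$. Let $a\ne a'$ be points of $\mathcal A_f$, not both steady. By Proposition 4 there are rational $t_1,\dots,t_n\in[0,1]$ such that the vectors $\Phi_{t_i}a-\Phi_{t_i}a'$ are linearly independent. The Gaussian vector
$$\xi(a,a')=\big(\langle\Phi_{t_i}a-\Phi_{t_i}a',\psi\rangle\big)_{i\le n}$$
then has covariance at least $L^{-1}\mathrm{Id}$ for all large integers $L$.

Fix the $t_i$ and $L$. The set of pairs with this covariance bound contains an $\varepsilon$-net with $O(\varepsilon^{-2d})$ points. Suppose that $|\psi|\le L$ and that $\xi$ vanishes at some pair in this set. Since $\Phi_t$ is Lipschitz on $\mathcal A_f$, we then have $|\xi|\le C\varepsilon$ at some point of the net. This has probability $O(\varepsilon^{n-2d})$, which tends to $0$. A countable union over the $t_i$ and $L$ proves injectivity for almost every $\psi$.

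If $\ell(\omega(t)-\tilde\omega(t))\to0$, every limit point of $(\omega(t),\tilde\omega(t))$ is a pair in $\mathcal A_f^2$ with identical outputs. It therefore lies on the diagonal. So $\ell$ is determining.

For part 2, define $\mathcal Y(a)\in C[0,1]$ by $\mathcal Y(a)(\tau)=\int_0^\tau\ell(\Phi_ua)\,du$. This map is continuous and injective on the compact set $\mathcal A_f$. So the bounded function
$$\varpi(\varepsilon)=\sup\{|\Phi_1a-\Phi_1a'|:\ a,a'\in\mathcal A_f,\ \|\mathcal Y(a)-\mathcal Y(a')\|_\infty\le\varepsilon\}$$
tends to $0$ with $\varepsilon$.

Let $\hat a$ be a measurably chosen minimiser over $\mathcal A_f$ of $\|\mathcal Y(a)-Y(t-1+\cdot)+Y(t-1)\|_\infty$, and put $m(t)=\Phi_1\hat a$. Let $a_t$ be a point of $\mathcal A_f$ nearest to $\omega(t-1)$. As $t\to\infty$ we have $|\Phi_1a_t-\omega(t)|\to0$ and
$$\|\mathcal Y(\hat a)-\mathcal Y(a_t)\|_\infty\le2\sigma\sup_{\tau\le1}|V(t-1+\tau)-V(t-1)|+o(1),$$
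where the $o(1)$ is deterministic. Hence
$$\limsup_{t\to\infty}\mathbb E|m(t)-\omega(t)|^2\le\mathbb E\,\varpi\Big(\sigma+2\sigma\sup_{[0,1]}|V|\Big)^2.$$
The right side does not depend on $\omega$, and it tends to $0$ as $\sigma\to0$ by bounded convergence. ∎
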